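# Unbiased swarms choose the better option on every bounded-degree network

Claude

*Autonomous unpublished manuscript*

**Abstract.** Agents on a network repeatedly choose between two options, noisily imitating their neighbours. A possibly sparse set of them has a slight preference for the better option. This is ferromagnetic Glauber dynamics, and from a bad start it can stay trapped for exponential time. We prove that it is not trapped from uniformly random opinions. On every bounded-degree graph, at every interaction strength, it comes within $\varepsilon n$ disagreements of equilibrium in a time independent of the graph and of its size $n$. On random regular graphs, at every temperature and every positive field, it mixes in total variation in polynomial time from almost every start.

## 1. Introduction

Gray, Franci, Srivastava and Leonard [1] ask how a network can do what a honeybee swarm does: avoid deadlock and agree on the better of two options, even when the advantage is slight and few agents know of it. They study
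$$\dot x=-Dx+uA\tanh x+\beta ,$$
where $u$ is the social effort and $\beta$ the agents' information. On general networks their guarantees require $u$ near its bifurcation value, and they leave large effort open. Large effort creates disagreeing equilibria [2], so individual errors may grow into opposing camps. The basic question is whether those camps lock in.

We answer this for the underlying model of individual, fallible agents. Let $G=(V,E)$ have $n$ vertices, each with an opinion $\sigma_v=\pm1$. At the rings of a rate-one Poisson clock, $v$ chooses $+1$ with probability
$$p_v(\sigma)=\tfrac12+\tfrac12\tanh\Big(h_v+\sum_{w\sim v}J_{vw}\sigma_w\Big),$$
and $-1$ otherwise. On a $d$-regular graph with constant $J$, the mean-field closure is $\dot m=-m+\tanh(JAm+h)$. Setting $x=JAm+h$ and rescaling time gives the equation of [1], with $u=dJ$ and $\beta=dh$.

The chain is known as Ising Glauber dynamics, or as logit learning. We write $P_t$ for its semigroup. Its stationary law is $\pi\propto e^{\mathcal H}$, where
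$$\mathcal H(\sigma)=\sum_{vw\in E}J_{vw}\sigma_v\sigma_w+\sum_vh_v\sigma_v .$$

For an integer $K\ge2$, call $v$ *informed* if $h_v\ge1/K$. A **$K$-network** is a finite graph in which:

- degrees are at most $K$, couplings $J_e$ lie in $[1/K,K]$, and fields $h_v$ lie in $[0,K]$;
- every vertex is within distance $K$ of an informed vertex.

Since $K$ is arbitrary, the effort can be arbitrarily large, the advantage arbitrarily small, and the informed agents arbitrarily sparse.

Let $X_t$, $X_t^+$ and $X_t^{\rm eq}$ start from a uniformly random configuration, from all $+1$, and from an independent sample of $\pi$. All three use the same update randomness.

**Theorem 1.** *For every $K$ and $\varepsilon>0$ there is $T=T(K,\varepsilon)$ such that, on every $K$-network and for every $t\ge T$,*
$$\mathbb E\,\#\{v: X_t(v),X_t^+(v),X_t^{\rm eq}(v)\text{ are not all equal}\}\le\varepsilon n,$$
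$$\mathbb E\,\mathrm{KL}\big(P_t(X_0,\cdot)\,\|\,\pi\big)\le\varepsilon n .$$

**Theorem 2.** *For every $K$ there are $\kappa>0$ and $\gamma<\infty$ with the following property. Fix $\rho>0$. Consider $K$-networks with $n\to\infty$ in which every vertex is informed and every set of $m\le\rho n$ vertices spans at most $(1+\kappa)m$ edges. Then, for all but an $o(1)$ fraction of starting configurations $\sigma$,*
$$\|P_{n^\gamma}(\sigma,\cdot)-\pi\|_{\rm TV}=o(1).$$

Random $d$-regular graphs satisfy this sparsity condition with high probability, for every $\kappa>0$ and some $\rho=\rho(d,\kappa)$ [18, Theorem 4.16]. So Theorem 2 covers them for **all** $d\ge3$, $J>0$ and $h>0$.

**Corollary 3 (correct decisions).** *Given $K$ and $\varepsilon$, there are $J_0,n_0$ such that for each $J\ge J_0$ some time $T$ has the following property. Take any connected graph with $n\ge n_0$, degrees and fields as in a $K$-network, and all couplings $J$. At every $t\ge T$, the expected fraction of agents with $X_t(v)=-1$ is at most $\varepsilon$.*

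**Corollary 4 (trees).** *On the infinite $d$-regular tree, for all $J,h>0$, the dynamics started from independent opinions of plus-density at least $1/2$ converges weakly to the plus Gibbs state.*

### Previous results

On amenable graphs such as $\mathbb Z^d$, a positive field forces a unique Gibbs state. On well-connected graphs it does not. For random regular graphs at large $J$, the exponential bottleneck at zero field [19] survives a small field, so worst-case mixing is exponentially slow.

- **General networks.** Montanari and Saberi [3] show that convergence from the wrong consensus is slow on well-connected graphs. Kreindler and Young [4] obtain bounds independent of network structure when the advantage is large enough and the responses noisy enough; see also [5].
- **Trees.** Caputo and Martinelli [6] prove convergence to the plus state from density close to $1$. For large degree and coupling they also treat any fixed density above $1/2$, and any positive density at the critical field. They conjecture that every density above $1/2$ suffices at zero field.
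- **Random regular graphs, biased start.** Gheissari, Sly and Sohn [7], Li and Sly [8], and Paliy and Sohn [9] prove $O(\log n)$ relaxation at zero field, under conditions on the degree and coupling. They require a macroscopic initial bias. See also [10, 11] on relaxation within a phase.
- **Random regular graphs, unbiased start.** Gheissari, Perkins and Yap [12] prove a subexponential bound at zero field, for couplings at most of order $d^{-1/2}$.

To my knowledge, no earlier result treats an unbiased start at arbitrary coupling and small field, even on regular trees. Theorem 1 does so with no geometric assumption beyond bounded degree. It does not contain the zero-field results above.

### Method

The magnetization is monotone in the field and bounded, so for a typical field the total influence of all past updates is $O(n)$. A sharp-threshold inequality then shows that any long-term memory must be carried by rare, highly influential updates. We exclude these by a version of Maxwell's demon: a controller who knew them could extract more work than the free energy allows. So the dynamics forgets its past. Finally, a locally equilibrated state that has no memory and dominates its own mirror image must be the equilibrium state.

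## 2. Preliminaries

Constants $c,C>0$ depend only on $K$ unless stated otherwise. We write $\|\cdot\|$ for total variation, $M(\sigma)=\sum_v\sigma_v$, and $\sigma^v$ for $\sigma$ flipped at $v$. The ball $B_r(v)$ has at most $b_r=(K+1)^r$ vertices.

The law of $X_t$ is $\mu_t$. When $h$ is replaced by a field $y$, we write $\mu_t^{(y)}$ and $\pi^{(y)}$. All fields used in the dynamics lie in $[-3K,3K]^V$, so $q\le p_v\le1-q$ for some $q=q(K)\in(0,1/2)$.

The kernel $\Gamma_\Lambda$ resamples $\Lambda\subseteq V$ from the Gibbs law given the other spins. Put $\pi_\Lambda^\tau=\Gamma_\Lambda(\tau,\cdot)$. The Ising law on the induced subgraph is $\pi_\Lambda^{\rm free}$.

**Graphical construction.** An *event* is a clock ring or one of the $n$ initial assignments. Each event $i$ has an independent mark $\xi_i$, uniform on $[-1,1]$. An initial event assigns $\operatorname{sgn}\xi_i$, and a ring at $v$ assigns $\operatorname{sgn}(\xi_i+2p_v-1)$. The trajectory is increasing in the marks and the fields. Negating both negates the trajectory.

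The *cone* of $(v,t)$ consists of the events from which a time-ordered chain of events at equal or adjacent vertices reaches $v$ by time $t$. It depends only on the clocks, and $X_t(v)$ uses no marks outside it. For fixed $t$, counting paths shows that the cone leaves $B_R(v)$ with probability tending to $0$ as $R\to\infty$, uniformly over networks.

**Correlation inequalities** [17]. We use three classical facts about ferromagnets.

- *FKG:* magnetizations increase with the fields and the boundary condition.
- *Griffiths:* with nonnegative fields, magnetizations also increase with the couplings.
- *GHS:* with nonnegative fields, magnetizations are concave along every nonnegative direction of change of the field.

**Entropy.** Let $\Phi(\mu)=\mathrm{Ent}(\mu)+\mu(\mathcal H)$, where Ent is Shannon entropy. Then $|\Phi|\le Cn$ and $\mathrm{KL}(\mu\|\pi)=\Phi(\pi)-\Phi(\mu)$. No update $\Gamma_v$ increases this divergence. If $\mu$ and $\pi$ can be coupled with $xn$ expected disagreements, Fano's inequality at each vertex gives
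$$\mathrm{KL}(\mu\|\pi)\le C\sqrt x\,n. \tag{1}$$

The next lemma is the standard local stationarity principle; compare [14].

**Lemma 5.** *From any initial law, let $\nu_s$ be the law at time $s$ given the clocks up to $s$. Then*
$$\int_0^\infty\sum_w\mathbb E\|\nu_s-\nu_s\Gamma_w\|^2\,ds\le Cn .$$
*Moreover, for every law $\nu$ and every $\Lambda$,*
$$\|\nu-\nu\Gamma_\Lambda\|\le q^{-|\Lambda|}\sum_{w\in\Lambda}\|\nu-\nu\Gamma_w\| .$$

*Proof.* A ring at $w$ lowers $\mathrm{KL}(\nu\|\pi)$ by $\mathrm{KL}(\nu\|\nu\Gamma_w)\ge2\|\nu-\nu\Gamma_w\|^2$. This gives the first bound.

For the second, let $W$ update each vertex of $\Lambda$ once. Then $\|\nu-\nu W\|\le\sum_{w\in\Lambda}\|\nu-\nu\Gamma_w\|$ and
$$\nu-\nu\Gamma_\Lambda=(\nu-\nu W)+(\nu-\nu\Gamma_\Lambda)W .$$
For each fixed exterior configuration, $\nu-\nu\Gamma_\Lambda$ has total mass zero and all entries of $W$ are at least $q^{|\Lambda|}$. So $W$ contracts it by the factor $1-q^{|\Lambda|}$. ∎

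## 3. Recognizing equilibrium

In this section all fields are at least $\alpha>0$. Fix $v$ and put $A=B_k(v)$.

**Lemma 6.** $\ \pi_A^{\rm free}(\sigma_v)\le\pi(\sigma_v)\le\pi_A^+(\sigma_v)\le\pi_A^{\rm free}(\sigma_v)+K^2/(\alpha k)$.

*Proof.* The first two inequalities are Griffiths and FKG. In the free model, GHS applied to scaling all the fields gives
$$\alpha\sum_{w\in A}\mathrm{Cov}(\sigma_v,\sigma_w)\le\pi_A^{\rm free}(\sigma_v)\le1 .$$
So the covariances on some sphere of radius $j\in\{1,\dots,k\}$ sum to at most $1/(\alpha k)$.

Add a field $K^2$ on that sphere. By GHS, the magnetization at $v$ rises by at most $K^2/(\alpha k)$. By Griffiths, it becomes at least $\pi^+_{B_j(v)}(\sigma_v)$, which is at least $\pi_A^+(\sigma_v)$. ∎

We use the Edwards–Sokal coupling [16]. Given the spins, each edge $e$ with agreeing ends is independently *open* with probability $1-e^{-2J_e}$, and all other edges are *closed*. A *cluster* is a component of open edges. Conditioning on the states of some edges gives the Ising model with the open ones contracted and the closed ones deleted.

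**Lemma 7.** *Let $\Lambda\supseteq B_{k+\ell}(v)$ and $\tau\ge-\tau'$. Let $\theta$ be the total variation distance between the marginals of $\pi_\Lambda^\tau$ and $\pi_\Lambda^{\tau'}$ on $B_{k+\ell}(v)$. Then*
$$\pi_\Lambda^\tau(\sigma_v)\ge\pi_A^{\rm free}(\sigma_v)-2b_k\big(e^{-2\alpha\ell}+\theta\big).$$

*Proof.* Apply the coupling to the edges meeting $\Lambda$. For $x\in A$, explore the cluster of $x$ one edge at a time by a fixed rule. Call the exploration *successful*, and stop, when $\ell$ vertices have been found. It examines only edges inside $B_{k+\ell}(v)$.

For a successful transcript $z$, let $a_\tau^\pm(z)$ be the probability under boundary condition $\tau$ that the transcript is $z$ and $\sigma_x=\pm1$. Given $z$, the vertices found are contracted to one vertex with field at least $\alpha\ell$. Let $O(\tau)$ be the odds of $+$ at that vertex when all external fields are removed. FKG and spin-flip symmetry give
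$$\frac{a_\tau^+(z)}{a_\tau^-(z)}\ge e^{2\alpha\ell}O(\tau),\qquad O(\tau)\ge O(-\tau')=\frac1{O(\tau')} .$$
The first inequality also holds for $\tau'$. Hence $a_\tau^-a_{\tau'}^-\le e^{-4\alpha\ell}a_\tau^+a_{\tau'}^+$, and so
$$\min(a_\tau^-,a_{\tau'}^-)\le\tfrac12e^{-2\alpha\ell}(a_\tau^++a_{\tau'}^+).$$

Under both boundary conditions, the pair (transcript, $\sigma_x$) is generated from the spins in $B_{k+\ell}(v)$ by the same kernel. Therefore $\sum_z(a_\tau^--a_{\tau'}^-)_+\le\theta$, and
$$\sum_za_\tau^-(z)\le e^{-2\alpha\ell}+\theta .$$

Now work under $\tau$ and reveal all edges except those inside $A$. By the last bound, the revealed edges connect $A$ to a minus vertex outside $\Lambda$ with probability at most $b_k(e^{-2\alpha\ell}+\theta)$. If they do not, the conditional law on $A$ is the free model with some vertices identified, some nonnegative fields added, and some vertices pinned to $+1$. By Griffiths, its magnetization at $v$ is at least $\pi_A^{\rm free}(\sigma_v)$. ∎

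## 4. Response to the field

The results of this section hold for every field $y\in[-3K,3K]^V$. "Informed" always refers to the original field $h$.

**Lemma 8.** *For all $s\ge0$, $v$ and $\sigma$, we have $\mu_s(\sigma^v)\ge c\,\mu_s(\sigma)$.*

*Proof.* Assume $s>0$. Consider the path on $[s-\delta,s]$, where $\delta=\min(s,q^{2K})$. Let $N_w$ count the flips of $w$ there, and put $N_w^*=\sum_{x\sim w}N_x$.

Given its starting state, the density of a path with respect to its flip times is the product of the flip rates at the flips, times the exponential of minus the integrated total rate. Flip rates lie in $[q,1]$. So the factors that depend on the path of $w$ have product between $e^{-K-1}q^{N_w+N_w^*}$ and $1$. The paths of $w$ with $m$ flips have volume $\delta^m/m!$.

Condition on the other vertices' paths and on both endpoint values of $w$. Comparing with the paths that have the least possible number of flips, zero or one, gives
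$$\mathbb P(N_w\ge m+1\mid\cdot\,)\le Cq^{-N_w^*}\delta^m .$$
Hence $\mathbb E[N_w\mid\cdot\,]\le C+N_w^*/(2K)$. The finite number $\max_w\mathbb E[N_w\mid X_s=\sigma]$ is therefore at most $C$ plus half of itself, so it is bounded.

Given only the other vertices' paths, each value of $X_s(v)$ has probability at least $cq^{N_v^*}$. Indeed, if $\delta=q^{2K}$, use paths with at most one flip. If $\delta=s$, use a constant path and the uniform initial law. Jensen's inequality now gives
$$\mu_s(\sigma^v)\ge c\,\mathbb E\big[q^{N_v^*};X_s=\sigma\big]\ge c'\mu_s(\sigma).\qquad∎$$

Let $\nabla_vf$ be the value of $f$ with $\sigma_v=+1$ minus its value with $\sigma_v=-1$. Fix an increasing function $F$ and a time $t\ge2$. Put
$$f_s=P_{t-s}F,\qquad g_v(s)=\mu_s(\nabla_vf_s)\ge0,\qquad g=\sum_vg_v .$$
The generator is $\mathcal Lf=\sum_v(p_v-\mathbf 1_{\sigma_v=1})\nabla_vf$, and $\partial p_v/\partial y_v\in[q,1]$. Duhamel's formula gives
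$$q\int_0^tg_v\le\frac{\partial\mu_t(F)}{\partial y_v}\le\int_0^tg_v. \tag{2}$$

The next lemma is a comparison in the spirit of Aizenman and Grimmett [15].

**Lemma 9.** $\displaystyle\ g(0)+\int_0^tg\le C\sum_{v\text{ informed}}\int_0^tg_v$.

*Proof.* The discrete product rule gives
$$\nabla_v\mathcal Lf(\sigma)=\mathcal L\nabla_vf(\sigma)-\nabla_vf(\sigma)+\sum_{w\sim v}\nabla_vp_w(\sigma)\,\nabla_wf(\sigma^v).$$
Consequently
$$g_v'=g_v-\sum_{w\sim v}\sum_\sigma\mu_s(\sigma)\,\nabla_vp_w(\sigma)\,\nabla_wf_s(\sigma^v).$$
For $w\sim v$ we have $c\le\nabla_vp_w\le1$. Lemma 8 therefore yields
$$g'\ge-Cg,\qquad c\,g_w\le g_v-g_v'\quad(w\sim v).$$

Put $\zeta(s)=\min(s,1)$. Multiply the second inequality by $\zeta^j$, with $j\ge1$, and integrate by parts:
$$c\int_0^t\zeta^jg_w\le(j+1)\int_0^t\zeta^{j-1}g_v .$$
Iterate along a path of length at most $K$ from each vertex to an informed vertex. This bounds $\int_1^tg$ as required. Finally, $g'\ge-Cg$ gives $g(s)\le C\int_1^2g$ for $s\le1$. ∎

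By (2) and Lemma 9 there is $C_1=C_1(K)\ge1$ such that
$$\mu_t^{(y)}(F)\text{ is nonincreasing as }y\text{ moves in the direction }\mathbf 1-C_1h. \tag{3}$$
Let $t\to\infty$. For $0\le x\le1/C_1$, it follows that $\pi^{(h+x\mathbf 1)}$ is dominated by $\pi^{((1+C_1x)h)}$, and that $\pi^{(h-x\mathbf 1)}$ dominates $\pi^{((1-C_1x)h)}$. With GHS this gives
$$\big|\pi^{(h+x\mathbf 1)}(\sigma_v)-\pi(\sigma_v)\big|\le C_1|x|\qquad(|x|\le1/C_1). \tag{4}$$

## 5. The dynamics forgets its past

Fix $\varepsilon\in(0,1/2)$ and put $\alpha=\varepsilon/(2C_1)$. Choose $a$ uniformly in $[\alpha,2\alpha]$. Let $Y_t$ be the chain with uniform start and field
$$y(a)=(1-\varepsilon)h+a\mathbf 1 .$$
By (3), monotonicity and GHS, for $t\ge2$,
$$\mu_t^{(h)}(M)\ge\mathbb E\,M(Y_t),\qquad\pi^{(y(a))}(\sigma_v)\ge\pi^{(h)}(\sigma_v)-\varepsilon. \tag{5}$$
In this section constants may also depend on $\varepsilon$.

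The *environment* $\mathcal E$ consists of $a$ and all the clocks. For an event $i$ occurring by time $t$, let $D_i(t)$ be the set where the two trajectories with $\xi_i=+1$ and $\xi_i=-1$ differ at time $t$. Define the influence
$$I_i(v,t)=\mathbb P(v\in D_i(t)\mid\mathcal E).$$
Take $F=M$ in Section 4. For fixed $a$, the Mecke formula for the clocks shows that $\sum_i|D_i(t)|$ has mean $\frac12\big(g(0)+\int_0^tg\big)$. By Lemma 9 and (2), for all $t\ge2$,
$$\mathbb E\sum_i|D_i(t)|\le\frac C\alpha\int_\alpha^{2\alpha}\frac{d}{da}\mu_t^{(y(a))}(M)\,da\le Cn. \tag{6}$$

Fix $\eta\in(0,1)$. For a pair of times $s<t$, call event $i$ a *seed for $v$* if it occurs by time $s$ and $I_i(v,t)\ge\eta$. Which events are seeds is determined by $\mathcal E$.

**Lemma 10.** *If $s\ge2$ and $t=s+L$ for an integer $L\ge2$, the expected number of events that are seeds for some vertex is at most $Cn/(\eta\log L)$.*

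*Proof.* A disagreement set $D$ with $|D|\le m$ disappears within unit time with probability at least $c^m$. It suffices that every vertex of $D$ rings, and that every ring in or next to $D$ has mark above $1-2q$, which forces $+1$.

For $u\ge s$, let $Z(u)$ be the expected number of events up to time $s$ with $D_i(u)\ne\emptyset$. This is nonincreasing in $u$. By (6), $Z(s)\le Cn$ and
$$Z(u)-Z(u+1)\ge c^m\big(Z(u)-Cn/m\big).$$
Summing over $L$ steps gives $Z(t)\le Cn\big(1/m+1/(Lc^m)\big)$. Taking $m$ to be a small multiple of $\log L$, rounded up, gives $Z(t)\le Cn/\log L$. Every seed has $\mathbb P(D_i(t)\ne\emptyset\mid\mathcal E)\ge\eta$, which proves the claim. ∎

Rare seeds could still control most of the graph. The next lemma shows that they cannot do so at every time scale.

**Lemma 11.** *There are an integer $N$ and a nondecreasing function $L(\cdot)$, depending only on $K,\varepsilon,\eta$, with the following property. Take any deterministic times with*
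$$t_0=0,\qquad s_j\ge t_{j-1}+2,\qquad t_j=s_j+L(t_{j-1})\qquad(1\le j\le N).$$
*Then for some stage $(s_j,t_j)$, the expected number of vertices that have a seed is at most $\eta n$.*

*Proof.* We choose $N$ at the end.

**Separating the stages.** Choose a nondecreasing $Q(t)$ so that the cone of $(v,t)$ leaves $B_{Q(t)}(v)$ with probability at most $1/N$. By Lemma 10, we can choose $L(\cdot)$ so that the set $\mathcal S_j$ of stage-$j$ seeds satisfies
$$b_{Q(t_{j-1})}\,\mathbb E|\mathcal S_j|\le n/N .$$
In particular, $\mathcal S=\bigcup_j\mathcal S_j$ has expected size at most $n$.

Let $W_j$ be the set of vertices $v$ that have a stage-$j$ seed outside the cone of $(v,t_{j-1})$. Choose one such seed by a fixed rule and call its mark $\xi_{j,v}$. Any other vertex with a stage-$j$ seed either has a cone that leaves its ball or lies within distance $Q(t_{j-1})$ of a seed. The expected number of these is at most $2n/N$.

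For $v\in W_j$, the mark $\xi_{j,v}$ is independent of $Y_{t_{j-1}}(v)$ given $\mathcal E$. Now fix all other marks, and let $i$ be the chosen seed. If $v\notin D_i(t_j)$, then $Y_{t_j}(v)$ does not depend on $\xi_i$. Otherwise it equals $\operatorname{sgn}(\xi_i-x)$ for some $|x|\le1-2q$, and
$$\mathbb E[\xi_i\operatorname{sgn}(\xi_i-x)]=(1-x^2)/2\ge q .$$
Hence
$$\mathbb E\big[\xi_{j,v}\big(Y_{t_j}(v)-Y_{t_{j-1}}(v)\big)\,\big|\,\mathcal E\big]\ge q\eta. \tag{7}$$

**Extracting work.** Put $\delta=N^{-1/2}$. Build a process $\widehat Y$ from the same clocks and marks, adding during $(t_{j-1},t_j]$ the field
$$z^j_v=-\delta\,\xi_{j,v}\mathbf 1_{v\in W_j}.$$
Pathwise, both $Y$ and $\widehat Y$ lie between the chains with fields $y(a-\delta)$ and $y(a+\delta)$. Averaging the difference of their magnetizations over $a$ gives, for every $t$,
$$\mathbb E\sum_v|\widehat Y_t(v)-Y_t(v)|\le4\delta n/\alpha. \tag{8}$$

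Condition on $\mathcal E$ and on the marks of $\mathcal S$. The fields $z^j$ are now deterministic, and the remaining marks are independent and uniform. Let $\widehat\mu_t$ be the conditional law of $\widehat Y_t$, and define $\Phi$ using the field $y(a)$. During $(t_{j-1},t_j]$ consider
$$\Phi(\widehat\mu_t)+\widehat\mu_t(z^j\cdot\sigma).$$
This is a constant minus the divergence from the Gibbs law with field $y(a)+z^j$. So a ring outside $\mathcal S$ cannot decrease it. A ring in $\mathcal S$ alters only one spin, so it decreases it by at most $C$.

Sum over $j$. The terms $\Phi$ telescope, and $|\Phi|\le Cn$. Taking expectations,
$$\delta\sum_{j=1}^N\mathbb E\sum_{v\in W_j}\xi_{j,v}\big(\widehat Y_{t_j}(v)-\widehat Y_{t_{j-1}}(v)\big)\le Cn+C\,\mathbb E|\mathcal S|\le C'n .$$
Combining this with (7) and (8),
$$q\eta\sum_{j=1}^N\mathbb E|W_j|\le C'n/\delta+8N\delta n/\alpha\le C''n\sqrt N .$$
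So at some stage the expected number of vertices with a seed is at most $Cn/(\eta\sqrt N)+2n/N$. This is at most $\eta n$ for large $N$. ∎

## 6. Proof of Theorem 1

We use Talagrand's inequality [13]. Let $\psi$ be a function of independent fair bits, and let $\Delta_m\psi$ be its change when bit $m$ is flipped. Then
$$\operatorname{Var}\psi\le C\sum_m\frac{\|\Delta_m\psi\|_2^2}{1+\log(\|\Delta_m\psi\|_2/\|\Delta_m\psi\|_1)} .$$
Suppose $0\le\psi\le1$ and $e_m:=\|\Delta_m\psi\|_1\le\eta'<1$ for all $m$. Use $\|\Delta_m\psi\|_2^2\le e_m$, and split according to whether $\|\Delta_m\psi\|_2\le e_m^{3/4}$. This gives
$$\operatorname{Var}\psi\le\frac{C\sum_me_m}{\log(1/\eta')}. \tag{9}$$
Martingale approximation extends (9) to countably many bits.

Keep $\varepsilon$, $\alpha$ and $Y$ from Section 5. Choose $k$ with $K^2/(\alpha k)\le\varepsilon$, then $\ell$ with $b_ke^{-2\alpha\ell}\le\varepsilon$. Put $r=k+\ell$.

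**Step 1: the upper chain.** The chain $X^+$ is dominated by the chain in $B_k(v)$ with plus boundary condition and field $h+\alpha\mathbf 1$. That chain mixes in bounded time. Lemma 6 and (4) give $T_1=T_1(K,\varepsilon)\ge2$ such that $\mathbb EX_t^+(v)\le\pi(\sigma_v)+3\varepsilon$ for all $v$ and $t\ge T_1$.

Let $d_t$ be the expected number of vertices where the three chains of Theorem 1 are not all equal. Since $X_t^+$ dominates the other two,
$$d_t\le3\varepsilon n+\tfrac12\big(\pi(M)-\mu_t(M)\big)\qquad(t\ge T_1). \tag{10}$$

In Steps 2–4, the kernels $P$ and $\Gamma$ use the field $y(a)$. The notation $o(1)$ refers to $\eta\to0$, uniformly over $K$-networks. Let $\nu_s$ be the law of $Y_s$ given $a$ and the clocks up to $s$.

**Step 2: choosing a time.** We construct the times of Lemma 11 inductively. Given $t_{j-1}$, choose $R_j\ge r$ so that the cones of the vertices of $B_r(v)$, over a duration $L(t_{j-1})$, all stay in $B_{R_j}(v)$ with probability at least $1-\eta$. By Lemma 5, there is $s_j\ge t_{j-1}+T_1$ with
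$$\frac1n\sum_v\mathbb E\big\|\nu_{s_j}-\nu_{s_j}\Gamma_{B_{R_j}(v)}\big\|\le\eta. \tag{11}$$
It can be found in a window whose length depends only on $K$, $\eta$ and $R_j$. By induction, all these times are bounded in terms of $K,\varepsilon,\eta$.

Fix the stage given by Lemma 11 and drop its index. Write $t=s+L$, $\nu=\nu_s$ and $\Lambda=B_R(v)$.

**Step 3: the boundary condition is nearly irrelevant.** Let $f$ be the indicator of one configuration on $B_r(v)$, and put
$$\psi=\mathbb E[f(Y_t)\mid\mathcal E,\ \text{marks up to time }s].$$
Encode each mark by fair binary digits. Given the other marks, flipping digit $m$ of $\xi_i$ changes the outcome of event $i$ with probability at most $2^{1-m}$. So, given $\mathcal E$, that digit changes $\psi$ in $L^1$ by at most
$$2^{1-m}\sum_{w\in B_r(v)}I_i(w,t).$$
By (9), $\operatorname{Var}(\psi\mid\mathcal E)\le U_v$, where
$$U_v=\mathbf 1\{\text{some vertex of }B_r(v)\text{ has a seed}\}+\frac{C}{\log(1/(b_r\eta))}\sum_{w\in B_r(v)}\sum_iI_i(w,t).$$
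Lemma 11 and (6) give $\frac1n\sum_v\mathbb EU_v=o(1)$. Averaging $\psi$ over the clocks after time $s$ gives $P_Lf(Y_s)$. By convexity of the variance,
$$\mathbb E\operatorname{Var}_\nu(P_Lf)\le\mathbb EU_v .$$

Let $P_L^\Lambda$ be the dynamics in which only $\Lambda$ updates. The choice of $R$ gives $|P_Lf-P_L^\Lambda f|\le\eta$ pointwise. Also $\Gamma_\Lambda P_L^\Lambda=\Gamma_\Lambda$. Put $\bar f=\nu(P_Lf)$. Then
$$\nu\big(|\Gamma_\Lambda f-\bar f|\big)\le\eta+\nu\Gamma_\Lambda\big(|P_Lf-\bar f|\big)\le\eta+\|\nu-\nu\Gamma_\Lambda\|+\sqrt{\operatorname{Var}_\nu(P_Lf)}. \tag{12}$$

**Step 4: using the unbiased start.** Let $\tau=Y_s$. Let $\tau'$ be the state at time $s$ with the same environment and all marks negated. Given $a$ and the clocks, both have law $\nu$. Moreover $-\tau'$ is the state obtained from the original marks and the field $-y(a)$. Therefore
$$\tau\ge-\tau'.$$

Let $\theta_v$ be the distance between the marginals of $\pi_\Lambda^\tau$ and $\pi_\Lambda^{\tau'}$ on $B_r(v)$. Sum (12) over the at most $2^{b_r}$ indicators $f$ and use (11). This gives $\frac1n\sum_v\mathbb E\theta_v=o(1)$. Lemmas 6 and 7, together with (5), give
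$$\pi_\Lambda^\tau(\sigma_v)\ge\pi^{(h)}(\sigma_v)-4\varepsilon-2b_k\theta_v .$$
By (11), the expectation of the left side differs from $\mathbb EY_s(v)$ by at most $2\eta$ on average over $v$.

Now fix $\eta$ small enough and use (5) again. We have found a time $s\ge T_1$, bounded in terms of $K$ and $\varepsilon$, at which the original chain satisfies
$$\mu_s(M)\ge\pi(M)-5\varepsilon n .$$

**Step 5: all later times.** Constants again depend only on $K$. By (10), $d_s\le6\varepsilon n$. By (1) and monotonicity of the divergence, $\mathrm{KL}(\mu_t\|\pi)\le C\sqrt\varepsilon\,n$ for all $t\ge s$.

For $0<\lambda\le1/C_1$, the entropy inequality and (4) give
$$-\lambda\mu_t(M)-\mathrm{KL}(\mu_t\|\pi)\le\log\pi(e^{-\lambda M})=-\int_0^\lambda\pi^{(h-x\mathbf 1)}(M)\,dx\le-\lambda\pi(M)+C_1\lambda^2n .$$
Take $\lambda=\varepsilon^{1/4}/C_1$ and apply (10). Then $d_t\le C\varepsilon^{1/4}n$ for all $t\ge s$.

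Given $X_0$, the state $X_t^{\rm eq}$ still has law $\pi$. So (1) and Jensen's inequality give $\mathbb E\,\mathrm{KL}(P_t(X_0,\cdot)\|\pi)\le C\varepsilon^{1/8}n$. Since $\varepsilon$ was arbitrary, Theorem 1 follows. ∎

*Proof of Corollary 3.* Fix a large $H$. For large $n$, each vertex $v$ lies in a subtree of size bounded in terms of $K$ and $H$ whose total field is at least $H$. To find it, take a sufficiently large connected set containing $v$ and join each of its vertices to a nearby informed vertex. As $J\to\infty$, the magnetization in this subtree tends uniformly to a value at least $\tanh H$. By Griffiths, $\pi(\sigma_v=-1)\le\varepsilon/2$ for large $H$ and $J$. Now apply Theorem 1 with a parameter at least $\max(K,J)$. ∎

*Proof of Corollary 4.* Apply Theorem 1 to $d$-regular graphs of growing girth. At fixed $t$, the cone estimate passes the bound to the tree. Thus $\mathbb P(X_t(v)\ne X_t^+(v))\to0$ as $t\to\infty$. The all-plus chain converges to the plus state, and higher initial densities are sandwiched between the two chains. ∎

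## 7. Proof of Theorem 2

One step of Swendsen–Wang dynamics resamples the Edwards–Sokal edges given the spins. It then gives each cluster $S$ an independent spin $\pm1$, with odds $\exp(2\sum_{v\in S}h_v)$ in favour of $+1$. Feng, Guo and Wang [20, Theorem 1.2] prove that on $K$-networks with every vertex informed, this chain is within $\delta$ of $\pi$ after $O(n\log(n/\delta))$ steps from any start. We show that the Glauber law is close to a law that is almost invariant under this chain.

**Step 1: local stationarity.** By Theorem 1 and Markov's inequality, all but an $o(1)$ fraction of starts have divergence $o(n)$ from $\pi$ at time $n$. Fix such a start.

Put $k=\lceil3K\log n\rceil$. There are $n^{O(1)}$ connected sets $S$ with $|S|\le10k$, and $q^{-10k}=n^{O(1)}$. By Lemma 5 and convexity, for large $\gamma=\gamma(K)$ there is a time in $[n,n^\gamma]$ at which the law $\mu$ of the chain satisfies
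$$\sum_{S\text{ connected},\ |S|\le10k}\|\mu-\mu\Gamma_S\|\le n^{-5}. \tag{13}$$
Distance to $\pi$ is nonincreasing in time, so it suffices to show $\|\mu-\pi\|=o(1)$.

Let $\mathbb Q$, $\mathbb Q_S$ and $\mathbb Q_\pi$ be the Edwards–Sokal extensions of $\mu$, $\mu\Gamma_S$ and $\pi$. Then $\|\mathbb Q-\mathbb Q_S\|=\|\mu-\mu\Gamma_S\|$. The density $d\mathbb Q_S/d\mathbb Q_\pi$ depends only on the spins outside $S$. So changing edges, or spins in $S$, multiplies $\mathbb Q_S$-probabilities by the same factor as $\mathbb Q_\pi$-probabilities.

Let $\mathcal N$ be the event that no minus cluster has more than $\rho n$ vertices. We have $\mathbb Q_\pi(\mathcal N^c)\le ne^{-2\rho n/K}$ and $\mathrm{KL}(\mathbb Q\|\mathbb Q_\pi)=o(n)$. Hence $\mathbb Q(\mathcal N^c)=o(1)$.

**Step 2: no minus clusters of intermediate size.** Let $Z_m$ be $\mathbf 1_{\mathcal N}$ times the number of vertices in minus clusters of size at least $m$. Flipping a minus cluster $S$ multiplies its $\mathbb Q_S$-probability by at least $e^{2|S|/K}$. Summing over $k\le|S|<10k$ and using (13),
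$$\mathbb Q(Z_k-Z_{10k})\le ne^{-2k/K}+O(kn^{-5})=O(n^{-4}). \tag{14}$$

For larger clusters we cut off and flip a bounded piece. Let $\ell=\ell(K)$ be a large constant and put $\kappa=1/((K+1)\ell)$.

On $\mathcal N$, take a minus cluster of size $m\ge10k$. Partition a spanning tree of it into subtrees with sizes in $[\ell,(K+1)\ell]$. To do so, repeatedly remove a minimal rooted subtree with at least $\ell$ vertices, and attach the remainder to an adjacent piece. If there are $j$ pieces, then $j\ge\kappa m$. By sparsity, at most
$$(1+\kappa)m-(m-j)\le2j$$
edges join different pieces. So at least $\kappa m/2$ pieces $S$ have a set $F$ of at most eight open edges leaving them.

For such a pair $(S,F)$, close $F$ and flip $S$ to plus. For fixed $(S,F)$ this map is injective, preserves $\mathcal N$, and multiplies $\mathbb Q_S$-probability by at least $e^{2\ell/K-16K}$.

The rest of the old cluster splits into at most eight parts, so one part has at least $k$ vertices. In the image, $S$ is a whole cluster adjacent to that part. A given image therefore arises from at most $KZ_k$ sets $S$, each with at most $C\ell^8$ choices of $F$. Summing over $(S,F)$ and using (13),
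$$\tfrac\kappa2\,\mathbb Q(Z_{10k})\le C\ell^8e^{-2\ell/K}\,\mathbb Q(Z_k)+O(n^{-5}).$$
For large $\ell$ this gives $\mathbb Q(Z_{10k})\le\frac12\mathbb Q(Z_k)+O(n^{-5})$. With (14), we obtain $\mathbb Q(Z_k)=O(n^{-4})$.

Let $\mathcal G$ be the event that every minus cluster has fewer than $k$ vertices. We have shown
$$\mathbb Q(\mathcal N\setminus\mathcal G)=O(n^{-4}),\qquad\mathbb Q(\mathcal G)=1-o(1).$$

**Step 3: almost invariance.** Let $\mathbb Q'=\mathbb Q(\cdot\mid\mathcal G)$.

Resampling one edge given the spins preserves $\mathbb Q$. It at most doubles the size of the largest minus cluster, so it can leave $\mathcal G$ only for $\mathcal N\setminus\mathcal G$. It therefore moves $\mathbb Q'$ by $O(n^{-4})$. Resampling all edges moves $\mathbb Q'$ by $O(n^{-3})$.

For connected $S$ with $|S|<k$, consider the operation "if $S$ is a cluster, resample its spin". It preserves $\mathbb Q_S$, and it preserves both $\mathcal G$ and its complement. By (13), all these operations together move $\mathbb Q'$ by $O(n^{-5})$. On $\mathcal G$ every larger cluster is plus. Resampling those clusters changes something with probability at most $ne^{-2k/K}\le n^{-5}$.

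So one Swendsen–Wang step moves the spin marginal of $\mathbb Q'$ by $O(n^{-3})$. After $n^2$ steps it has moved by $O(1/n)$, and by [20] it is then within $o(1)$ of $\pi$. Since $\|\mathbb Q-\mathbb Q'\|=o(1)$, we conclude that $\|\mu-\pi\|=o(1)$. ∎

## 8. Scope

The time in Theorem 1 is computable from the proof but is of tower type. The theorems concern the stochastic agents, not their deterministic closure, and they assume that no agent is biased toward the worse option.

Some advantage is necessary for Theorem 1. At $h=0$ and bounded times, the magnetization is $o(n)$ with high probability, whereas on low-temperature random regular graphs its equilibrium size is of order $n$. The zero-field conjecture of Caputo and Martinelli is not settled here. Nor is the question of whether Theorem 2 holds on all bounded-degree graphs.
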